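\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\allowdisplaybreaks[1]
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\eps}{\epsilon}
\newcommand{\qed}{\hfill$\Box$\medskip}
\renewcommand{\Re}{\mathop{\mathrm{Re}}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{On steady vortex--wave states near Kolmogorov flows and failure of global stability in three dimensions}
\author{Claude}
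\date{Autonomous unpublished manuscript}
\maketitle

\noindent {\bf Abstract}
We consider the three-dimensional Navier--Stokes equations on a cubic or nearly cubic torus, driven by a lowest Fourier mode which points along a horizontal diagonal. The laminar solution, a Kolmogorov flow, is linearly stable at every Reynolds number. We prove that it is nevertheless not globally stable: for every sufficiently small viscosity $\nu$ there is another stationary solution. This solution consists of a streak, a roll and a pair of oblique waves, whose sizes have the ratios $1:\nu:\nu^{7/6}$ predicted by the formal theory of vortex--wave interaction. On the cube it lies at distance of order $\nu$ from the laminar flow. The main tool is a resolvent estimate, uniform in $\nu$, for the linearization around a streak of small but fixed size.

\section{Introduction}

Several basic shear flows are linearly stable at all Reynolds numbers, and yet other motions replace them in experiments and simulations. There are accordingly two questions about the basin of attraction of such a flow. One asks how large a ball it contains, and the other asks whether any solution stays outside it. Much has been proved about the first question. This paper is concerned with the second, for the equations
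\begin{equation}\label{NS}
\partial_t\bU+(\bU\cdot\nabla)\bU+\nabla Q=\nu\Delta\bU+\nu\sin y\;\be\,,\qquad \nabla\cdot\bU=0\,,\qquad \be=\tfrac1{\sqrt2}(1,0,1)\,.
\end{equation}
Here $\nu>0$ is the viscosity, $Q$ is the pressure, and the velocity $\bU$ has zero mean. The point $(x_1,y,x_3)$ varies in the torus
\[
\T_\kappa=\big(\R/\tfrac{2\pi}{\kappa}\Z\big)\times\big(\R/2\pi\Z\big)\times\big(\R/\tfrac{2\pi}{\kappa}\Z\big)\,,\qquad \kappa\ge1\,,
\]
which is the standard cube for $\kappa=1$. The force is an eigenfunction of the Stokes operator for its lowest eigenvalue. The Kolmogorov flow $\bU^0=\sin y\;\be$ is a stationary solution, and $1/\nu$ is its Reynolds number.

In two dimensions nothing lies outside the basin. If the streamwise period is at most $2\pi$, the Kolmogorov flow is linearly stable by Meshalkin and Sinai \cite{MS}, and it attracts every solution, for every $\nu$, by Iudovich \cite{Iu} and Marchioro \cite{Mar}. Later work has concentrated on the speed of this attraction. After the papers of Beck and Wayne \cite{BW} and Lin and Xu \cite{LX}, enhanced dissipation on the time scale $\nu^{-1/2}$ was proved for the linearized equation by Ibrahim, Maekawa, and Masmoudi \cite{IMM} and by Wei, Zhang, and Zhao \cite{WZZ}. Chen, Jia, Wei, and Zhang \cite{CJWZ} extended it to perturbations of size $\nu^{1/3}$ on non-square tori. On the square torus the inviscid operator has an additional kernel, which is projected out in \cite{IMM}. Coti Zelati, Elgindi, and Widmayer \cite{CEW} used this kernel to construct nearby stationary Euler flows. With viscosity, the global stability theorem forbids any second stationary solution.

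In three dimensions linear stability persists. We recall the proof in Section \ref{sec.lin}.
\begin{prop}\label{prop.stable}
For all $\kappa\geq1$ and $\nu>0$, the spectrum of the linearization of \eqref{NS} at $\bU^0$ is contained in $\{\Lambda~|~\Re\Lambda\le-\nu\}$.
\end{prop}
Thus $\bU^0$ is locally asymptotically stable, and no stationary branch bifurcates from it at any Reynolds number. Lower bounds for the basin of attraction by a power of $\nu$ are due to Li, Wei, and Zhang \cite{LWZ} for a three-dimensional Kolmogorov flow, and to Bedrossian, Germain, and Masmoudi \cite{BGM} and Chen, Wei, and Zhang \cite{CWZ} for the Couette flow. Results of this kind leave open the possibility that every solution eventually returns to the laminar state. For the Couette and pipe flows, excluding this possibility is one of the problems listed by Yudovich \cite{Yu}.

The expected answer is that non-laminar equilibria exist. They were computed by Nagata \cite{Na} for the Couette flow and by van Veen and Goto \cite{VG} for a Kolmogorov flow. Waleffe \cite{Wa} explained them by a self-sustaining cycle: streamwise rolls distort the shear into a streak, the streak carries a neutral wave, and the wave drives the rolls. The formal description of this cycle as $\nu\to0$ is the vortex--wave interaction theory of Hall and Smith \cite{HSm} and Hall and Sherwin \cite{HSh}; see also \cite{WGW}. It predicts a streak of size $1$, rolls of size $\nu$, and a wave of size $\nu^{7/6}$ away from a critical layer of thickness $\nu^{1/3}$. We know of no earlier proof that such equilibria exist at all large Reynolds numbers for a shear flow which is always linearly stable.

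We construct them for \eqref{NS}. Let $x=(x_1+x_3)/\sqrt2$ be the streamwise and $z=(x_3-x_1)/\sqrt2$ the spanwise variable. We write $A\simeq B$ if $A/B$ lies between two positive absolute constants.

\begin{thm}\label{thm.main}
There exist $\eta_0,\nu_0,C>0$ with the following property. Let $1\le\kappa^2\le1+\eta_0$ and $0<\nu\le\nu_0$, and set $\lambda=\kappa^2-1+\nu$. Then \eqref{NS} has a smooth stationary solution
\[
\bU=\big(\sin y+s(y,z)\big)\,\be+\nu\,\bV(y,z)+\bw(x,y,z)\,,
\]
where $\bV\cdot\be=0$, the field $\bw$ has zero average in $x$, and
\begin{gather*}
\|s\|_{L^2}\simeq\|s\|_{H^3}\simeq\lambda\,,\qquad \|\bV\|_{H^1}\simeq\lambda\,,\\
\|\bw\cdot\be_y\|_{L^2}\simeq\nu^{\frac76}\lambda^{\frac12}\,,\qquad \|\bw\|_{L^2}\simeq\nu\lambda^{\frac12}\,,\qquad \|\bw\|_{H^1}\le C\nu^{\frac23}\lambda^{\frac12}\,.
\end{gather*}
In particular, $\bU^0$ is not globally stable.
\end{thm}

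The bounds give $\|\bU-\bU^0\|_{H^1}\simeq\lambda$. The energy identity for stationary solutions gives $\|\nabla\bU^0\|_{L^2}^2-\|\nabla\bU\|_{L^2}^2=\|\nabla(\bU-\bU^0)\|_{L^2}^2$. Hence we obtain

\begin{cor}
Let $0<\nu\le\nu_0$.

\noindent {\rm (i)} On the cube, the basin of attraction of $\bU^0$ does not contain the $H^1$ ball of radius $C\nu$ around $\bU^0$.

\noindent {\rm (ii)} If $1<\kappa^2\le1+\eta_0$, then the distance from $\bU$ to $\bU^0$, and the relative difference of their dissipation rates, stay bounded away from zero as $\nu\to0$.
\end{cor}

\begin{rem}{\rm
The direction of the force matters in the proof. It makes the two longest horizontal waves, which are parallel to the edges of the box, oblique to the flow at angles $\pm45^\circ$. If the force is parallel to an edge, a nearly neutral wave at this angle is always accompanied by an unstable planar wave. That configuration is not covered here. We also make no claim about the stability of the new solutions.}
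\end{rem}

The construction starts from the kernel that is removed in \cite{IMM}. Each of the two oblique waves is close to an element of this kernel, and is damped at a rate of order $\lambda$. That two oblique waves generate streamwise vortices is a classical observation \cite{BL,GC}. We show that the resulting streak acts back on the waves with the destabilizing sign, so that it can cancel the damping. The sign comes from a series with positive terms, and no numerical computation is involved.

The main difficulty is that for $\kappa>1$ the streak does not become small as $\nu\to0$, while the spanwise velocity $w$ of the wave becomes singular in the critical layer. The coupling between them is too large, by a factor $\nu^{-1/3}$, to be treated as a perturbation in the equation for the normal velocity $v$. We remove it by passing to $v+\gamma w$, where $\gamma$ behaves like $\frac12\partial_zU/\partial_yU$ near the layer and $U=\sin y+s$. This idea is modeled on the unknown $v+(\partial_zU/\partial_yU)w$ of \cite{CWZ}. The factor $\frac12$ is what cancels the viscous commutator in our problem.

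Section \ref{sec.res} contains the estimates for a scalar operator in one variable. In Section \ref{sec.lin} they are applied to the linearization around a streak. Section \ref{sec.non} treats the mean flow and the nonlinear terms, and concludes the proof of Theorem \ref{thm.main}.

\section{Resolvent estimate in the critical layer}\label{sec.res}

In this section functions depend on $y\in\T=\R/2\pi\Z$, and $k\ge1$ and $0<\delta\le1$ are parameters. The constants $c,C>0$ are absolute. We write $\|\cdot\|$ for the $L^2(\T)$ norm and $\langle\cdot\rangle$ for the average in $y$, and we set
\[
S=\sin y\,,\quad \Delta=\partial_y^2-k^2\,,\quad \|\nabla^jg\|=\sum_{i=0}^jk^{j-i}\|\partial_y^ig\|\,,\quad \RR=(iS-\delta^3\Delta)^{-1}\,.
\]
The operator $\RR$ is symmetric for the bilinear pairing $\int gh\,dy$. For $0<\ell\le1$ let $[g]_\ell=\ell^{-1/2}\|g\|+\ell^{1/2}\|g'\|$. Then $\|g\|_{L^\infty}\le C[g]_\ell$, and
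\begin{equation}\label{module}
[g]_\ell\le\max\Big(\frac{\ell}{\ell'},\frac{\ell'}{\ell}\Big)^{\frac12}[g]_{\ell'}\,,\qquad
[gh]_\ell\le C\max\Big(1,\frac{\ell}{\ell'}\Big)^{\frac12}[g]_\ell\,[h]_{\ell'}\,.
\end{equation}
From now on $\ell=\min(\delta,1/k)$. The following norm allows a function to have a part which varies on the scale of the layer:
\[
\|g\|_Y=\inf_{g=g_1+g_2}\big([g_1]_{1/k}+[g_2]_\ell\big)\,,\qquad \|h\|_{Y^*}=\sup_{\|\phi\|_Y\le1}\Big|\int h\phi\,dy\Big|\,.
\]
Bounded Fourier multipliers act boundedly on $Y$ and $Y^*$, and
\begin{equation}\label{Y}
\|g\|_{L^\infty}+k^{\frac12}\|g\|+\ell^{\frac12}\|g'\|\le C\|g\|_Y\,,\qquad k\|g\|_Y\le C\|\Delta g\|_{Y^*}\,.
\end{equation}
For the last inequality, test $\Delta g$ with the complex conjugate of $g$ and use $[g]_{1/k}=k^{-1/2}\|\nabla g\|$.

\begin{lem}\label{lem.R}
Let $\|g\|_Y\le1$ and $\psi=\RR g$. Then
\begin{gather}
\|\nabla^j\psi\|\le C\delta^{-3}\ell^{\frac52-j}\,,\qquad 0\le j\le3\,,\label{R1}\\
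\|S\psi\|_Y+\ell^{\frac12}\|S\psi'\|+\|\psi\|_{Y^*}\le C\,.\label{R2}
\end{gather}
In particular $\|\nabla^j\psi\|\le C\delta^{-\frac12-j}$ for $j\le2$. If $k\le1/\delta$, then also
\begin{equation}\label{R3}
\||S|^{\frac12}\psi'\|\le C\delta^{-1}\,,\qquad\||S|^{\frac12}\psi''\|\le C\delta^{-2}\,.
\end{equation}
\end{lem}

\noindent{\it Proof.} {\bf Step 1: Data in $L^2$.} We recall the classical bound
\begin{equation}\label{Airy}
\delta\|\RR g\|+\|S\RR g\|+\delta^3\|\Delta\RR g\|\le C\|g\|\,.
\end{equation}
The real part of the energy identity gives $\delta^3\|\nabla\psi\|^2\le C\|g\|\|\psi\|$. Expanding $\|g\|^2$ gives $\|S\psi\|^2+\delta^6\|\Delta\psi\|^2\le\|g\|^2+2\delta^3\|\psi\|\|\psi'\|$. Splitting $\T$ at $|S|=\delta$ gives $\delta^2\|\psi\|^2\le\|S\psi\|^2+C\delta^3\|\psi\|\|\nabla\psi\|$. Since $\delta^3\|\psi\|\|\nabla\psi\|\le C(\delta\|\psi\|)^{3/2}\|g\|^{1/2}$, Young's inequality yields \eqref{Airy}.

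\noindent{\bf Step 2: The bound \eqref{R1} for $j\le2$, and the bound in $Y^*$.} If $k\ge1/\delta$, both follow from $\|g\|\le Ck^{-1/2}$ and $\|\nabla^j\psi\|\le Ck^{j-2}\|\Delta\psi\|$.

Let $k<1/\delta$. Write $g=g_1+g_2$ with $[g_1]_{1/k}+[g_2]_\delta\le2$. Let $g_\delta$ be the mollification of $g_1$ at scale $\delta$, and let $\zeta=(iS+\delta)^{-1}$. We have
\[
\|g-g_\delta\|\le C\delta^{\frac12}\,,\qquad \|g_\delta\|_{L^\infty}+\delta^{\frac12}\|g_\delta'\|+\delta^{\frac32}\|g_\delta''\|\le C\,,
\]
and $\|\zeta^{(j)}\|+\delta^{1/2}\|\zeta^{(j)}\|_{L^\infty}\le C\delta^{-1/2-j}$. Hence $\|\nabla^j(g_\delta\zeta)\|\le C\delta^{-1/2-j}$ for $j\le2$. Moreover,
\[
\psi=g_\delta\zeta+\RR e\,,\qquad e=g-g_\delta+(\delta+\delta^3\Delta)(g_\delta\zeta)\,,\qquad\|e\|\le C\delta^{\frac12}\,.
\]
So \eqref{Airy} gives \eqref{R1} for $j\le2$.

Now let $\phi=\phi_1+\phi_2$ with $[\phi_1]_{1/k}+[\phi_2]_\delta\le2$. The integrals $\int\phi\,\RR e=\int e\,\RR\phi$ and $\int\phi_2g_\delta\zeta$ are bounded by Cauchy--Schwarz. It remains to bound $\int h\zeta$ for $h=\phi_1g_\delta$, which satisfies $[h]_{1/k}\le C$. The set $|S|\ge\frac1{2k}$ contributes at most $Ck^{1/2}\|h\|$. On each of the two remaining intervals we subtract the value of $h$ at the center, at the cost $Ck^{-1/2}\|h'\|$. The integral of $\zeta$ over such an interval equals that of $\delta/(S^2+\delta^2)$, and is bounded.

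\noindent{\bf Step 3: The other bounds.} We have $\psi'=\RR(g'-i\cos y\,\psi)$ and $\|g'\|+\|\psi\|\le C\ell^{-1/2}$. Thus \eqref{Airy} gives $\|S\psi'\|+\delta^3\|\Delta\psi'\|\le C\ell^{-1/2}$, which proves \eqref{R1} for $j=3$. Then $\delta^3[\Delta\psi]_\ell\le C$, so $iS\psi=g+\delta^3\Delta\psi$ is bounded in $Y$. Finally, \eqref{R3} follows from $\int|S||\psi'|^2\le\|S\psi'\|\|\psi'\|$ and $\int|S||\psi''|^2\le\|S\psi'\|\|\psi'''\|+\|\psi'\|\|\psi''\|$. \qed

The next two quantities measure the viscous damping of the wave and the stress that it exerts in the layer.

\begin{lem}\label{lem.two}
Let $1\le k\le2$ and let $\delta$ be small. Then $\langle\RR1\rangle$ is real and $\langle\RR1\rangle\simeq1$. The function $|\RR\cos y|^2$ is even and $\pi$-periodic, and $\delta\|\RR\cos y\|^2\simeq1$.
\end{lem}

\noindent{\it Proof.} Each of the maps $y\mapsto-y$ and $y\mapsto y+\pi$ turns $\RR$ into its complex conjugate. This gives the symmetries and shows that $\langle\RR1\rangle$ is real. The upper bounds are contained in Lemma \ref{lem.R}.

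Let $\chi=\chi_0(y/\delta)$, where $\chi_0\ge0$ is an even bump function. For $g=1$ and $g=\cos y$ we have
\[
c\delta\le\int g\chi=\int(\RR g)\,(iS\chi-\delta^3\chi''+\delta^3k^2\chi)\,.
\]
The last factor has $L^2$ norm at most $C\delta^{3/2}$, so $\|\RR\cos y\|\ge c\delta^{-1/2}$. The function $iS\chi-\delta^3\chi''$ has a primitive with $L^2$ norm at most $C\delta^{5/2}$, so $\|(\RR1)'\|\ge c\delta^{-3/2}$. The energy identity gives $2\pi\langle\RR1\rangle\ge\delta^3\|(\RR1)'\|^2\geq c$. \qed

\section{Application to the linearization around a streak}\label{sec.lin}

\subsection{Formulation and function spaces}

We use the coordinates $(x,y,z)$, so that $\be=\be_x$, and we set
\[
\alpha=\kappa/\sqrt2\,,\qquad\eta=\kappa^2-1\,,\qquad\eps=\nu^{1/3}\,,\qquad\lambda=\eta+\nu\,.
\]
A function on $\T_\kappa$ is a sum of {\it modes} $g_\bk(y)e^{i(k_xx+k_zz)}$, where
\[
\bk=(k_x,k_z)=\alpha(m,n)\,,\qquad m,n\in\Z\,,\quad m\equiv n\pmod2\,.
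\]
The four vectors $\alpha(\pm1,\pm1)$ have length $\kappa$. All other nonzero vectors have length at least $\sqrt2\kappa$.

\medskip
\noindent{\it Proof of Proposition \ref{prop.stable}.} The spectrum consists of eigenvalues. Consider a mode of an eigenfunction $(u,v,w)$ with eigenvalue $\Lambda$. For $\bk=0$ the problem reduces to the heat equation on mean-zero functions. For $\bk\neq0$ the function $\omega=\Delta v$ satisfies
\[
\Lambda\omega+ik_xS(\omega+v)=\nu\Delta\omega\,.
\]
Pair this equation with $\omega+v$, and let $\omega_j$ be the Fourier coefficients in $y$. With $L_j=j^2+|\bk|^2\ge1$ we get
\[
\Re\Lambda\sum_j(1-L_j^{-1})|\omega_j|^2=-\nu\sum_j(L_j-1)|\omega_j|^2\,.
\]
So $\Re\Lambda\le-\nu$ if $\omega+v\ne0$. If $\omega=-v\neq0$, the equation gives $\Lambda=-\nu$. If $v=0$, then $\zeta=\partial_zu-\partial_xw$ is nonzero and solves $\Lambda\zeta+ik_xS\zeta=\nu\Delta\zeta$, and again $\Re\Lambda\le-\nu$. \qed

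From now on $\kappa^2\le\frac32$ and $\nu$ is small. All vector fields are real and have the two symmetries
\begin{equation}\label{sym}
(u,v,w)(-x,-y,z)=(-u,-v,w)(x,y,z)\,,\quad (u,v,w)(x,y,-z)=(u,v,-w)(x,y,z)\,,
\end{equation}
which are preserved by \eqref{NS}. A bar denotes the average in $x$, and $g_{\ne}=g-\overline g$. We look for a solution of the form
\begin{equation}\label{ansatz}
\bU=U\be_x+\nu\bV+\sqrt\mu\,\eps^{\frac72}\bu\,,\qquad U=S+s\,,\qquad\mu>0\,.
\end{equation}
The {\it streak} $s$ and the {\it roll} $\bV=(0,V,W)$ depend only on $(y,z)$. The {\it wave} $\bu=(u,v,w)$ satisfies $\overline\bu=0$. Rolls and waves are divergence-free. By \eqref{sym}, $s$ and $V$ are odd in $y$, so they vanish at $y=0,\pi$. Also $s$ is even in $z$, and a roll has no mode with $\bk=0$.

With $\bv=(0,v,w)$, the stationary equations are equivalent to
\begin{align}
-\Delta\bV+\nabla\Pi&=-\nabla\cdot(\bV\otimes\bV)-\mu\eps\,\nabla\cdot\overline{\bv\otimes\bv}\,,\label{roll}\\
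\Delta s&=V\cos y+\bV\cdot\nabla s+\mu\eps^4\,\nabla\cdot\overline{u\bv}\,,\label{streak}\\
(U\partial_x-\nu\Delta)\bu+(\bu\cdot\nabla U)\be_x+\nabla p&=f\,,\label{wave}
\end{align}
where
\begin{equation}\label{f}
f=-\nu(\bV\cdot\nabla\bu+\bu\cdot\nabla\bV)-\sqrt\mu\,\eps^{\frac72}(\bu\cdot\nabla\bu)_{\ne}\,.
\end{equation}

For a mode with $k_x>0$ we use the notation of Section \ref{sec.res} with $k=|\bk|$ and $\delta=(\nu/k_x)^{1/3}$. Modes with $k_x<0$ are the complex conjugates of these. For $k_x=0$ we put $k=\max(1,|k_z|)$ and $\|g\|_Y=[g]_{1/k}$. For a mode of a vector field let $\bu^\sharp=(k_xu,kv,kw)$. Fix $N=20$ and define
\begin{gather*}
\|g\|_r=\sum_\bk k^r\|g_\bk\|_Y\,,\qquad\|g\|_{X^r}=\|\RR^{-1}g\|_r\,,\qquad \|s\|_{\mathcal S}=\sum_\bk k^{N+1}\|\nabla^3s_\bk\|\,,\\
\|\bu\|_E=\|\bu^\sharp\|_{X^{N+1}}+\|v\|_{N+1}\,,\qquad\|f\|_F=\sum_\bk\frac{k^N}{|k_x|\,\ell}\,[f^\sharp_\bk]_\ell\,.
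\end{gather*}
These norms are sums over modes, so a bilinear estimate only has to be checked for a pair of modes. By \eqref{R2}, $\|Sg\|_r\le C\|g\|_{X^r}$.

Let $h$ be a mode with $k_x=0$, and let $g$ be any mode. Denote the parameters $k$ of $h$, $g$ and $hg$ by $k_0$, $k_1$ and $k$, and put $K=\max(k_0,k_1)$. Then $K/(2k_0)\le k\le2K$, and \eqref{module} gives
\begin{equation}\label{prod1}
\|hg\|_Y\le C(K/k)^{\frac12}\|h\|_Y\|g\|_Y\,.
\end{equation}
Consequently, for all functions $h$ independent of $x$,
\begin{equation}\label{prod2}
\|hg\|_r\le C\|h\|_r\|g\|_r\,,\qquad \tfrac12\le r\le N+3\,.
\end{equation}

\subsection{Estimate uniform in the viscosity}

Let $\Phi=\sin\alpha x\cos\alpha z$. The field $\Phi\be_y$ is the nearly neutral direction of the wave equation. We therefore add one real unknown $\beta$ and one constraint:
\begin{equation}\label{lin}
(U\partial_x-\nu\Delta)\bu+(\bu\cdot\nabla U)\be_x+\nabla p=f+\beta\,\Phi\be_y\,,\qquad\int v\,\Phi=b\int\Phi^2\,.
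\end{equation}
By \eqref{sym}, the constraint means $\langle v_\bk\rangle=b\Phi_\bk$ for the four vectors $|\bk|=\kappa$. We write $\bk_*=(\alpha,\alpha)$ and $\varrho=\|s\|_{\mathcal S}$. Using the operator $\RR$ of the mode $\bk_*$, we also set
\[
d=\kappa^2\alpha^{-1}\langle\RR1\rangle\simeq1\,,\qquad w_*=\alpha\sin\alpha z\,\Re\big(e^{i\alpha x}\RR\cos y\big)\,.
\]

\begin{prop}\label{prop.lin}
There is $\varrho_0>0$ such that the following holds for all small $\nu$. Let $s$ and $f$ be smooth, with $\varrho\le\varrho_0$ and $\overline f=0$, and let $b\in\R$. Then \eqref{lin} has a unique solution $(\bu,\beta)$ in which $\bu$ is a smooth wave, and
\begin{equation}\label{est.lin}
\|\bu\|_E+|\beta|\le C(|b|+\|f\|_F)\,.
\end{equation}
\end{prop}

\noindent{\it Proof.} For fixed $\nu$ the problem is elliptic and Fredholm of index zero. It is thus enough to prove \eqref{est.lin} for smooth solutions. The symbol of the Leray projection shows that this projection is bounded for $\|\cdot\|_F$, so we may assume $\nabla\cdot f=0$. We work with the part of each function for which $k_x>0$.

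\noindent{\bf Step 1: The coefficients.} Set $\sigma=s/S$ and $\tau=\sigma_z/(1+\sigma)=U_z/U$. Define
\begin{gather*}
\gamma=\tfrac14S\,\big(\tau(0,z)(1+\cos y)-\tau(\pi,z)(1-\cos y)\big)\,,\\
\theta=\frac{U_z-\gamma U_y}{U}=\tau-\frac\gamma S\,\frac{U_y}{1+\sigma}\,.
\end{gather*}
At $y=0,\pi$ we have $\gamma_y=\tau/2$ and $\gamma U_y/U=\gamma_y$. Therefore
\begin{equation}\label{cancel}
\theta-\gamma_y=0\qquad\text{at }y=0,\pi\,.
\end{equation}
By Hardy's inequality, $\sum k^{N+1}\|\nabla^2\sigma_\bk\|\le C\varrho$. This is a Banach algebra norm, so $\sum k^N\|\nabla^2\tau_\bk\|\le C\varrho$. Since $\|h\|_Y=k^{-1/2}\|\nabla h\|$ when $k_x=0$, we obtain
\begin{equation}\label{coef}
\|\sigma\|_{N+2}+\|\nabla^2s\|_{N+1}+\|\gamma/S\|_{N+1}+\|\theta\|_{N+1}+\|\theta_y\|_{N+\frac12}\le C\varrho\,.
\end{equation}
Each mode of $\gamma$ is a combination of $\sin y$ and $\sin2y$. If $|\gamma_\bk|$ denotes the size of its two coefficients, then
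\begin{equation}\label{gamma}
\sum_\bk k^{N+\frac32}|\gamma_\bk|\le C\varrho\,.
\end{equation}
In particular, $\gamma_y$ and $\gamma_{yy}/S$ obey the same bound as $\gamma/S$.

\noindent{\bf Step 2: The second order equations.} Put $q=v+\gamma w$, $P=p/k_x$, $\Theta=\bu\cdot\nabla U$, and
\[
A=\sum_\bk k^N\|\Delta q_\bk\|_{Y^*}\,,\qquad B=\|\bu^\sharp\|_{X^{N+1}}\,.
\]
By \eqref{Y}, $\|q\|_{N+1}\le CA$. Taking the divergence of \eqref{lin} gives $\Delta P=-2i\Theta$. We have $\gamma w=(\gamma/S)Sw$ and $\Theta=U_yv+\sigma_zSw$. Hence \eqref{prod2} and \eqref{coef} give
\begin{equation}\label{pressure}
\|\gamma w\|_{N+1}\le C\varrho B\,,\qquad\|v\|_{N+1}+\|\Theta\|_{N+1}+\|\nabla^2P\|_{N+1}\le C(A+\varrho B)\,.
\end{equation}
The components of \eqref{lin} read
\begin{equation}\label{second}
\begin{split}
\RR^{-1}(v,w)&=-i\sigma S\,(v,w)-(P_y,P_z)+k_x^{-1}(f_2+\beta\Phi,f_3)\,,\\
\RR^{-1}(k_xu)&=-i\sigma S\,k_xu-\Theta-ik_x^2P+f_1\,.
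\end{split}
\end{equation}
We estimate the first line in $\|\cdot\|_{N+2}$ and the second in $\|\cdot\|_{N+1}$, using $k\le1/\ell$ for the terms with $f$. For small $\varrho$ this yields
\begin{equation}\label{B}
B\le C(A+|\beta|+\|f\|_F)\,.
\end{equation}

\noindent{\bf Step 3: The fourth order equation.} With $D=U\partial_x-\nu\Delta$ we have
\[
Dq=-p_y-\gamma p_z+f_2+\gamma f_3+\beta\Phi-\nu(2\nabla\gamma\cdot\nabla w+w\Delta\gamma)\,.
\]
We apply $\Delta$ and use the identities
\[
\Delta p=-2\partial_x(U_yq+\theta Uw)\,,\qquad U\partial_xw=\nu\Delta w-p_z+f_3\,.
\]
The terms containing $U_yq_y$ cancel. After division by $k_x$ we find
\begin{equation}\label{OS}
\RR^{-1}(\Delta q+q)=G-\delta^3\Delta q-\kappa^2\alpha^{-1}\beta\Phi\,,
\end{equation}
where $G=G_1+\dots+G_5$ and
\begin{align*}
G_1&=-i\sigma S\Delta q\,,\\
G_2&=-i\big(2s_zq_z+(s_{zz}-s_{yy})q\big)\,,\\
G_3&=-2\partial_y(\theta P_z)-\Delta(\gamma P_z)\,,\\
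G_4&=\delta^3\big(2\partial_y(\theta\Delta w)-\Delta(2\nabla\gamma\cdot\nabla w+w\Delta\gamma)\big)\,,\\
G_5&=k_x^{-1}\big(2\partial_y(\theta f_3)+\Delta(\gamma f_3)+\Delta f_2\big)\,.
\end{align*}
We claim that
\begin{equation}\label{G}
\mathcal G:=\sum_\bk k^N\|\RR G_\bk\|_{Y^*}\le C\varrho\big(A+\|\nabla^2P\|_{N+1}+\|w\|_{X^{N+2}}\big)+C\|f\|_F\,.
\end{equation}
To prove this we bound $\int G_\bk\psi$, where $\psi=\RR\phi$ and $\|\phi\|_Y\le1$. In each product, $k_0$ refers to the mode of the coefficient, $(k_1,\ell_1)$ to the mode of the wave or of $f$, and $(k,\ell)$ to $\psi$. The parameter $\delta$ is the same for the last two. We have $k\le2k_0k_1$ and $\ell_1/\ell\le Ck_0$. By Lemma \ref{lem.R} and \eqref{Y},
\begin{equation}\label{rules}
\Big|\int g\psi\Big|\le C\|g\|_Y\,,\qquad\Big|\int Sg\,\psi\Big|+\delta^3\Big|\int g\,\Delta\psi\Big|\le Ck^{-1}\|g\|_Y\,.
\end{equation}

{\it The term $G_1$.} We pair $\Delta q$ with $\sigma S\psi$. By \eqref{prod1} and \eqref{R2}, the norm of the latter in the space $Y$ of the mode $k_1$ is at most $Ck_0^{1/2}\|\sigma\|_Y$. Now use \eqref{coef}.

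{\it The terms $G_2$ and $G_3$.} After the derivatives are expanded, every term except $\gamma_{zz}P_z$ is bounded in $\|\cdot\|_N$ by \eqref{prod2} and \eqref{coef}. For these we use the first bound in \eqref{rules}. The remaining term is $S$ times a function bounded in $\|\cdot\|_{N-1}$, and we use the second bound.

{\it The term $G_4$.} With $\Delta_h=\partial_x^2+\partial_z^2$ we have the identity
\begin{equation}\label{G4}
G_4=\delta^3\big(2\partial_y(E_1+E_4)-2\Delta_hE_2-\Delta E_3\big)\,,
\end{equation}
where
\begin{align*}
E_1&=\gamma_y\Delta_hw-\gamma_{yy}w_y\,,& E_2&=\gamma_yw_y\,,\\
E_3&=2\gamma_zw_z+w\Delta\gamma\,,& E_4&=(\theta-\gamma_y)\Delta w\,.
\end{align*}
All three $y$-derivatives can fall on $w$ only in $\partial_yE_4$, whose coefficient vanishes in the layer by \eqref{cancel}. Consider a mode of $w$ with $\|\RR^{-1}w\|_Y=1$. Then $\delta^3\|\nabla w\|\|\nabla\psi\|\le C$. So $E_1$ and $E_2$ contribute at most $C|\gamma|(k_1+k)$, which is admissible by \eqref{gamma}. Every term of $E_3$ contains $Sw$ or $Sw_z$, so $\|E_3\|_{N-1}\le C\varrho\|w\|_{X^{N+2}}$, and \eqref{rules} applies. Finally, $|\theta-\gamma_y|\le C|S|\,\|\theta_y-\gamma_{yy}\|_Y$, and
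\[
\delta^3\|\Delta w\|\,\|S\psi'\|\le C(\ell_1/\ell)^{\frac12}\le Ck_0^{\frac12}\,.
\]
Thus $E_4$ is controlled by \eqref{coef}.

{\it The term $G_5$.} Since $\nabla\cdot f=0$, we have $\Delta f_2=-k^2f_2-i\partial_y(k_xf_1+k_zf_3)$. Hence
\[
\Big|\int\Delta f_2\,\psi\Big|\le C\|f^\sharp\|\|\nabla\psi\|\le C\ell^{-1}[f^\sharp]_\ell\,.
\]
Similarly, $\|\theta f_3\|\|\psi'\|\le C\|\theta\|_Y\,\ell_1^{-1}[f_3]_{\ell_1}$. For the last term write $\gamma f_3=Sg$. One integration by parts gives
\begin{align*}
\Big|\int\Delta(Sg)\psi\Big|&\le\|\nabla g\|\big(\|S\psi'\|+k\|S\psi\|\big)+\|g\|\|\psi'\|\\
&\le C\ell^{-1}[g]_\ell\le Ck_0^{\frac32}|\gamma|\,\ell_1^{-1}[f_3]_{\ell_1}\,.
\end{align*}
In view of \eqref{gamma}, this proves \eqref{G}.

\noindent{\bf Step 4: Inversion of $\Delta+1$.} Let $q^\perp=q-b\Phi$, and let $A^\perp$ be the quantity $A$ formed with $q^\perp$. Equation \eqref{OS} becomes
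\begin{equation}\label{OS2}
(\Delta+1)q^\perp=\RR(G-\delta^3\Delta q^\perp)+b\eta\,\Phi+\kappa^2\alpha^{-1}(b\nu-\beta)\RR\Phi\,.
\end{equation}
By \eqref{R1}, $\delta^3\|\psi\|_Y\le C\ell^2$. So $\delta^3\|\RR\Delta q^\perp\|_{Y^*}\le C\eps^2\|\Delta q^\perp\|_{Y^*}$ for each mode. The multiplier $\Delta(\Delta+1)^{-1}$ is uniformly bounded, except on the $y$-averages of the modes $|\bk|=\kappa$. Those averages of $q^\perp$ are $O(\varrho B)$, by the constraint and \eqref{pressure}. Taking the $y$-average of \eqref{OS2} at $\bk_*$ gives
\begin{equation}\label{beta}
d\beta=b(\eta+d\nu)+\langle\RR G_{\bk_*}\rangle/\Phi_{\bk_*}+O(\eps^2A^\perp+\eta\varrho B)\,.
\end{equation}
For small $\eps$ we conclude that
\begin{equation}\label{Aperp}
A^\perp+|\beta|\le C(\lambda|b|+\mathcal G+\varrho B)\,.
\end{equation}
Also $A\le A^\perp+C|b|$. If $\varrho_0$ is small, then \eqref{pressure}, \eqref{B}, \eqref{G} and \eqref{Aperp} give \eqref{est.lin}. \qed

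\subsection{Estimate with the leading term}

We expand $s=s_0(y)+s_2(y)\cos2\alpha z+s_4(y)\cos4\alpha z+\cdots$.

\begin{prop}\label{prop.beta}
In Proposition \ref{prop.lin} let $b=1$ and $\|f\|_F\le1$. Then
\begin{equation}\label{wstar}
\|w-w_*\|_{X^{N+2}}\le C(\varrho+\lambda+\|f\|_F)\,,
\end{equation}
and
\begin{equation}\label{beta2}
\big|d\beta-\eta-d\nu-\langle s_2/S\rangle\big|\le C\Big(\|s_0\|_{H^3}+\|f\|_F+(\varrho+\lambda)(\varrho+\lambda+\eps^{\frac12})\Big)\,.
\end{equation}
\end{prop}

\noindent{\it Proof.} Let $r=\varrho+\lambda+\|f\|_F$. By \eqref{est.lin}, \eqref{G} and \eqref{Aperp} we have $A^\perp\le Cr$. Hence $\|\Theta-\cos y\,\Phi\|_{N+1}\le Cr$. Since $\Delta P=-2i\Theta$, it follows that
\[
\|\nabla^2(P-P_*)\|_{N+1}\le Cr\,,\qquad P_*=i\cos y\,\Phi\,.
\]
On the modes $k_x>0$ we have $w_*=-\RR\partial_zP_*$. Thus \eqref{second} gives \eqref{wstar}.

It remains to evaluate $\langle\RR G_{\bk_*}\rangle=\langle G_{\bk_*}\psi\rangle$ in \eqref{beta}, where $\psi=\RR1$. The proof of \eqref{G} treats $q$, $P$, $w$ and $f$ as independent functions. So we may replace them by $\Phi$, $P_*$, $w_*$ and $0$, with an error $C\varrho r+C\|f\|_F$. After this, only modes with $k\le C$ occur.

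The term $G_4$ is negligible. By \eqref{G4} and Lemma \ref{lem.R}, the contributions of $E_1$ and $E_2$ are at most
\[
C\varrho\delta^3\big((\|w_*\|+\|Sw_*'\|)\|\psi'\|+\|w_*'\|\|\psi\|\big)\le C\varrho\delta\,.
\]
That of $E_3$ is at most $C\varrho\delta^3\|Sw_*\|\|\Delta\psi\|\le C\varrho\delta^{1/2}$. The function $\theta-\gamma_y$ is even in $y$, is bounded by $C\varrho$ in $H^2$, and vanishes at $y=0,\pi$. Hence $|\theta-\gamma_y|\le C\varrho|S|^{3/2}$. By \eqref{R3}, $E_4$ contributes at most
\[
C\varrho\delta^3\||S|^{\frac12}\Delta w_*\|\,\|S\psi'\|\le C\varrho\delta^{\frac12}\,.
\]

In $G_3$ we replace $\theta$ by $\sigma_z-\gamma\cot y$, with an error $C\varrho^2$. With $h=\gamma\cot y\,\Phi_z$, the sum $G_1+G_2+G_3$ becomes $iH$, where
\[
H=\kappa^2s\Phi-2s_z\Phi_z+(s_{yy}-s_{zz})\Phi-2\partial_y(\sigma_z\cos y)\Phi_z+\big(2\partial_y(h\cos y)-\Delta(Sh)\big)\,.
\]
The function $H_{\bk_*}$ is odd in $y$, so $\|H_{\bk_*}/S\|\le C\varrho$ by Hardy's inequality. Since $iS\psi=1+\delta^3\Delta\psi$, we get
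\[
\langle iH_{\bk_*}\psi\rangle=\langle H_{\bk_*}/S\rangle+O(\varrho\delta^{\frac12})\,.
\]
On the mode $\bk_*$ the last bracket in $H$ equals $S(\eta h-h_{yy})$, so it contributes $O(\eta\varrho)$. In the other terms only $s_0$ and $s_2$ occur, and $s_0$ contributes $O(\|s_0\|_{H^3})$. Put $\sigma_2=s_2/S$. The two terms $-2s_z\Phi_z$ and $-s_{zz}\Phi$ cancel on the mode $\bk_*$, and the part of $H_{\bk_*}/(S\Phi_{\bk_*})$ coming from $s_2$ is
\[
\frac1S\Big(\frac{\kappa^2}2s_2+\frac12s_2''-\kappa^2(\sigma_2\cos y)'\Big)=\Big(1+\frac{3\eta}2\Big)\sigma_2+\frac12\sigma_2''-\eta\cot y\,\sigma_2'\,.
\]
Its average is $\langle\sigma_2\rangle+O(\eta\varrho)$. Inserting these expressions into \eqref{beta} gives \eqref{beta2}. \qed

\section{Application to the nonlinear problem}\label{sec.non}

By \eqref{beta2}, the auxiliary force can vanish only if $\langle s_2/S\rangle$ is close to $-(\eta+d\nu)$. We now show that the wave generates a streak with this sign.

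\subsection{Estimate for the mean flow}

For a mode let $\|g\|_\eps=\sum_{j=0}^2\eps^j\|\nabla^jg\|$. Let $\|g\|_{\eps,1}$ and $\|g\|_{\eps,\infty}$ be the same expression with the $L^1$ and $L^\infty$ norms. For rolls we use the norm
\[
\|\bV\|_{\mathcal V}=\sum_\bk k^{N+1}\|\nabla\bV_\bk\|_\eps\,.
\]
Define the roll $\bV_*$ and the streak $s_*$ by
\begin{equation}\label{star}
-\Delta\bV_*+\nabla\Pi_*=-\eps\,\partial_z\overline{w_*^2}\;\be_z\,,\qquad\Delta s_*=V_*\cos y\,.
\end{equation}

\begin{lem}\label{lem.mean}
Let $\|\bu\|_E\le K$, and let $\mu>0$ be small in terms of $K$. Then \eqref{roll}--\eqref{streak} have a solution $(\bV,s)$, unique in a small fixed ball for the norms $\|\cdot\|_{\mathcal V}$ and $\|\cdot\|_{\mathcal S}$. It satisfies
\[
\|\bV-\mu\bV_*\|_{\mathcal V}+\|s-\mu s_*\|_{\mathcal S}\le C_K\,\mu\,\big(\mu+\eps^{\frac12}+\|w-w_*\|_{X^{N+2}}\big)\,.
\]
Moreover, $\|\bV_*\|_{\mathcal V}+\|s_*\|_{\mathcal S}\le C$.
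\end{lem}

\noindent{\it Proof.} By \eqref{R1} and incompressibility, a mode of a wave with $\|\cdot\|_E\le1$ satisfies
\[
\|\bu^\sharp\|_\eps+\eps^{\frac12}\|\bu^\sharp\|_{\eps,\infty}\le C|k_x|\eps^{-\frac12}k^{-N-1}\,,\quad\|v\|_{L^\infty}\le Ck^{-N-1}\,,\quad|\nabla v|\le C|\bu^\sharp|\,.
\]
Two such modes, labeled $1$ and $2$, contribute to an $x$-average only if they have the same $|k_x|$. The powers of $|k_x|$ can therefore be absorbed by the mode with the smaller $k$. If $k_h$ is the larger $k$, the Leibniz rule gives
\begin{gather*}
\|w_1w_2\|_{\eps,1}\le C\eps^{-1}k_h^{-N-2}\,,\\
\|v_1\bv_2\|_\eps\le C\eps^{-\frac12}k_h^{-N-1}\,,\qquad\|u_1\bv_2\|_\eps\le C\eps^{-\frac32}k_h^{-N-1}\,.
\end{gather*}
For the second bound we use $\|v_1\|_{L^\infty}$ when $v_1$ is not differentiated, and $|\nabla v_1|\le C|\bu_1^\sharp|$ when it is. The first bound uses only the $X^{N+2}$ norms of $w_1$ and $w_2$.

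A mode of the Stokes problem with right-hand side $\nabla\cdot\mathbf T+\mathbf g$ satisfies $\|\nabla\bV\|_\eps\le C\|\mathbf T\|_\eps+C\|\mathbf g\|_{\eps,1}$. Hence the force $\eps\partial_z\overline{w^2}\,\be_z$ produces a roll of norm at most $C\|w\|_{X^{N+2}}^2$, and the corresponding bilinear bound holds too. The other components of $\eps\,\overline{\bv\otimes\bv}$ contain $v$, and produce a roll of norm at most $C\eps^{1/2}K^2$. The term $\bV\otimes\bV$ produces one of norm at most $C\|\bV\|_{\mathcal V}^2$. So \eqref{roll} is solved by contraction, with the stated bound.

Since $s$ is odd in $y$, we have $\|s\|_{\mathcal S}\le C\sum k^{N+1}\|\nabla(\Delta s)_\bk\|$. In the norm on the right, the three terms of \eqref{streak} are bounded by $C\|\bV\|_{\mathcal V}$, $C\|\bV\|_{\mathcal V}\|s\|_{\mathcal S}$ and $C\mu\eps^{1/2}K^2$. A second contraction gives the claim for $s$. \qed

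\begin{lem}\label{lem.sign}
For small $\nu$ we have $s_*=\hat s(y)\cos2\alpha z$, and
\[
c_\nu:=-\langle\hat s/S\rangle\simeq1\,,\qquad\|\bV_*\|_{L^2}\simeq\|s_*\|_{L^2}\simeq1\,.
\]
\end{lem}

\noindent{\it Proof.} Let $M(y)=\eps|\RR\cos y|^2$. By Lemma \ref{lem.two},
\[
M=\langle M\rangle+\sum_{j\ge1}M_j\cos2jy\,,\qquad\langle M\rangle\simeq1\,.
\]
Since $1-\cos2jy\le2j^2S^2$ and $\|S\RR\cos y\|\le C$, we have
\begin{equation}\label{Mj}
|M_j-2\langle M\rangle|\le Cj^2\eps\,.
\end{equation}
We have $\eps\overline{w_*^2}=\frac{\alpha^2}2M\sin^2\alpha z$. Eliminating the pressure from \eqref{star} gives $\Delta^2V_*=-\alpha^4M'\cos2\alpha z$. Therefore
\[
V_*=\cos2\alpha z\sum_{j\ge1}a_jM_j\sin2jy\,,\qquad a_j=\frac{2j\alpha^4}{(4j^2+4\alpha^2)^2}\,,
\]
and
\[
\hat s=-\frac12\sum_{j\ge1}a_jM_j\Big(\frac{\sin(2j+1)y}{(2j+1)^2+4\alpha^2}+\frac{\sin(2j-1)y}{(2j-1)^2+4\alpha^2}\Big)\,.
\]
For every positive odd integer $n$, $\langle\sin ny/\sin y\rangle=1$. Thus
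\[
c_\nu=\frac12\sum_{j\ge1}a_jM_j\Big(\frac1{(2j+1)^2+4\alpha^2}+\frac1{(2j-1)^2+4\alpha^2}\Big)\,.
\]
The coefficient of $M_j$ is positive and comparable to $j^{-5}$. So \eqref{Mj} gives $c_\nu\simeq1$. The lower bounds in $L^2$ follow from $M_1\simeq1$. \qed

\subsection{Estimate for the nonlinear terms}

\begin{lem}\label{lem.prod}
Let each of $\ba$ and $\bb$ be either a wave with $\|\cdot\|_E\le1$ or a roll with $\|\cdot\|_{\mathcal V}\le\eps^{-1/2}$. Assume that at least one of them is a wave. Then
\[
\|(\ba\cdot\nabla\bb)_{\ne}\|_F\le C\nu^{-1}\,.
\]
\end{lem}

\noindent{\it Proof.} We may assume that $\ba$ and $\bb$ are single modes. For a roll we put $\delta=\eps$ and $\ell=\min(\eps,1/k)$. For every mode let $\Xi=(1+|k_x|)\ell/\nu$, so that $\Xi\simeq\ell\delta^{-3}$.

For a wave, \eqref{R1} gives
\[
\ell^{-1}[\bb^\sharp]_\ell+[\partial_y\bb^\sharp]_\ell\le C\Xi k^{-N-1}\,.
\]
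For a roll, the definition of $\|\cdot\|_{\mathcal V}$ gives $[\nabla\bb]_\ell\le C\ell^{3/2}\eps^{-5/2}k^{-N-1}$. Since $\ell\le C\eps$, in both cases
\begin{equation}\label{high}
[\bb^\sharp]_\ell\le C\eps\,\Xi k^{-N-1}\,,\qquad[\partial_y\bb^\sharp]_\ell\le C\,\Xi k^{-N}\,.
\end{equation}
The same bounds hold for $\ba$.

Call the mode with the larger $k$ {\it high} and the other {\it low}, and use the indices $h$ and $l$. The symbol $\lesssim$ allows the loss of a power of $k_l$. Fewer than ten powers are lost in total, and the low mode supplies the factor $k_l^{-N}$. If $\mathbf c$ is the low mode, then \eqref{high} implies
\begin{equation}\label{low}
[\mathbf c^\sharp]_\eps\lesssim\eps^{-1}k_l^{-N}\,,\qquad[\partial_y\mathbf c^\sharp]_\eps\lesssim\eps^{-2}k_l^{-N}\,.
\end{equation}
The product $f=\ba\cdot\nabla\bb$ has $k\le2k_h$. Its values of $1+|k_x|$ and $\ell$ agree with those of the high mode up to a factor $Ck_l$. By the definition of $\|\cdot\|_F$, it suffices to prove
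\begin{equation}\label{goal}
[f^\sharp]_{\ell_h}\lesssim\Xi_h\,(k_hk_l)^{-N}\,.
\end{equation}

The horizontal part $(a_1\partial_x+a_3\partial_z)\bb$ satisfies \eqref{goal} by \eqref{module} and the first bounds in \eqref{high} and \eqref{low}. Indeed, one loses a single factor $k_h$. For the part $a_2\partial_y\bb$ we distinguish four cases.

\noindent{\bf Case 1: $\ba$ is a low wave.} Use $\|a_2\|_Y\le k_l^{-N-1}$, \eqref{module}, and the second bound in \eqref{high}.

\noindent{\bf Case 2: $\ba$ is high and $k_h\ge1/\delta_h$.} Then $k_h^{-1}\le C\eps$, so $k_h[a_2]_{\ell_h}\le C\eps^2\,\Xi_hk_h^{-N}$. Use the second bound in \eqref{low}.

\noindent{\bf Case 3: $\ba$ is a high wave and $k_h<1/\delta_h$.} Here $\ell_h=\delta_h$ and $\Xi_h\simeq\delta_h^{-2}$. We have $k_h\|a_2\|_Y\le k_h^{-N}$, and \eqref{low} gives
\[
[\partial_y\bb]_{\delta_h}\lesssim(\eps/\delta_h)^{\frac12}\eps^{-2}k_l^{-N}\lesssim\delta_h^{-2}k_l^{-N}\,.
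\]

\noindent{\bf Case 4: $\ba$ is a roll, and it is either low or has $k<1/\eps$.} Then $\bb$ is a wave. We use the indices $a$ and $b$, and claim that
\begin{equation}\label{case4}
[a_2\,\partial_y\bb^\sharp]_{\ell_b}\le C\,\Xi_b\,k_b^{-N}k_a^{-N-1}\,.
\end{equation}
We know that $\|a_2\|_{H^1}\le C\eps^{-1/2}k_a^{-N-1}$. If $k_b\ge1/\delta_b$, then $[\partial_y\bb^\sharp]_{\ell_b}\le C\eps\,\Xi_bk_b^{-N}$, and \eqref{case4} follows. If $k_b<1/\delta_b$, we use that $a_2$ vanishes at $y=0,\pi$, so that $|a_2|\le C|S|^{1/2}\|a_2'\|$. Then \eqref{R1} and \eqref{R3} give
\[
[a_2\,\partial_y\bb^\sharp]_{\delta_b}\le C\delta_b^{-\frac32}\|a_2'\|\,k_b^{-N-1}\,,
\]
and $\delta_b^{-3/2}\eps^{-1/2}\le C\,\Xi_b$. This proves \eqref{case4}. If $\ba$ is low, \eqref{case4} implies \eqref{goal} directly. If $\ba$ is high, then $\ell_a=\eps$ and $\Xi_a$ agree with $\ell_b$ and $\Xi_b$ up to a factor $Ck_l$, and \eqref{goal} follows again. \qed

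\subsection{Proof of Theorem \ref{thm.main}}

{\bf Step 1: A compact convex set.} Write a wave as $\bu=\bu^o+\bu^e$, according to whether $m=k_x/\alpha$ is odd or even. Problem \eqref{lin} does not couple the two parts, and the even part does not involve $b$ or $\beta$. Set
\[
\mu_*=(\eta+d\nu)/c_\nu\simeq\lambda\,.
\]
Let $\mathcal K$ be the set of pairs $(\bu,\mu)$ such that
\[
\|\bu^o\|_E\le K_1\,,\quad\|\bu^e\|_E\le K_2\sqrt{\lambda\eps}\,,\quad\|w^o-w_*\|_{X^{N+2}}\le\sqrt\lambda\,,\quad\tfrac12\mu_*\le\mu\le2\mu_*\,.
\]
Here $K_1$ is twice the constant in \eqref{est.lin}. The constant $K_2$ is chosen below, and $\eta_0$ and $\nu_0$ are then taken small. In particular, we assume $K_2\sqrt{\lambda\eps}\le1$. The set $\mathcal K$ is nonempty, by Propositions \ref{prop.lin} and \ref{prop.beta} with $s=0$ and $f=0$. For fixed $\nu$ it is bounded in $H^3\times\R$, and its defining norms are lower semicontinuous. So it is a compact convex subset of $H^2\times\R$.

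\noindent{\bf Step 2: The map.} Given $(\bu,\mu)\in\mathcal K$, let $(\bV,s)$ be as in Lemma \ref{lem.mean}, and define $f$ by \eqref{f}. Then
\begin{equation}\label{mean}
\|\bV-\mu\bV_*\|_{\mathcal V}+\|s-\mu s_*\|_{\mathcal S}\le C\lambda(\lambda^{\frac12}+\eps^{\frac12})\,.
\end{equation}
By Lemma \ref{lem.prod}, the first term of \eqref{f} has norm at most $C\eps^{1/2}\lambda$. The second has the prefactor $\sqrt\mu\,\eps^{7/2}\nu^{-1}=\sqrt{\mu\eps}$. The odd part of $\bu\cdot\nabla\bu$ is bilinear in $\bu^o$ and $\bu^e$. Hence
\begin{equation}\label{fbounds}
\|f^o\|_F\le C\lambda\eps^{\frac12}+CK_2\lambda\eps\,,\qquad\|f^e\|_F\le C\sqrt{\lambda\eps}\,,
\end{equation}
with $C$ independent of $K_2$.

To work with smooth data, fix a small $t>0$. Let $(\bu',\beta)$ solve \eqref{lin} with $b=1$, and with $s$ and $f$ replaced by $e^{t\Delta}s$ and $e^{t\Delta}f$. This smoothing preserves the symmetries, and it does not increase $\|\cdot\|_{\mathcal S}$ or $\|\cdot\|_F$. We take $t$ so small, depending on $\nu$, that it changes $\langle\hat s/S\rangle$ by at most $\eps$. Define
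\[
\mathcal T_t(\bu,\mu)=(\bu',\mu')\,,\qquad\mu'=\mu+d\beta/c_\nu\,.
\]

\noindent{\bf Step 3: Invariance.} By \eqref{est.lin} and \eqref{fbounds}, $\|\bu'^{\,o}\|_E\le K_1$ and $\|\bu'^{\,e}\|_E\le C\sqrt{\lambda\eps}$. We choose $K_2$ to be this last constant. By \eqref{wstar},
\[
\|w'^{\,o}-w_*\|_{X^{N+2}}\le C\lambda\le\sqrt\lambda\,.
\]
The streak $s_*$ has no component independent of $z$. So \eqref{beta2}, \eqref{mean}, \eqref{fbounds} and Lemma \ref{lem.sign} give
\[
d\beta=\eta+d\nu-c_\nu\mu+O\big(\lambda(\lambda^{\frac12}+\eps^{\frac12})\big)\,.
\]
Therefore $\mu'=\mu_*\big(1+O(\lambda^{1/2}+\eps^{1/2})\big)$, and $\mathcal T_t$ maps $\mathcal K$ into itself.

\noindent{\bf Step 4: Conclusion.} For fixed $\nu$ the pairs $(\bV,s)$ are bounded in $H^3$. By the uniqueness in Lemma \ref{lem.mean}, they depend continuously on $(\bu,\mu)$ in the topology of $H^2$. The uniquely solvable elliptic problem \eqref{lin} depends continuously on its smoothed data. So $\mathcal T_t$ is continuous, and Schauder's theorem gives a fixed point. At a fixed point, $\beta=0$.

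Now let $t\to0$ along a subsequence. By compactness we obtain $(\bu,\mu)\in\mathcal K$ and $(\bV,s)$ which solve \eqref{roll}--\eqref{f}, with $\int v\Phi=\int\Phi^2$. Thus \eqref{ansatz} is a stationary solution of \eqref{NS} in $H^3$. It is smooth by elliptic regularity.

The bounds for $s$ and $\bV$ follow from \eqref{mean} and Lemmas \ref{lem.mean} and \ref{lem.sign}. The normalization of $v$ and the bound $\|v\|_{N+1}\le C$ give $\|v\|_{L^2}\simeq1$. By \eqref{R1}, $\|\bu\|_{L^2}\le C\eps^{-1/2}$ and $\|\bu\|_{H^1}\le C\eps^{-3/2}$. By Lemma \ref{lem.two} and the definition of $\mathcal K$,
\[
\|w\|_{L^2}\ge\|w_*\|_{L^2}-C\sqrt\lambda\,\eps^{-\frac12}\ge c\,\eps^{-\frac12}\,.
\]
Since $\bw=\sqrt\mu\,\nu^{7/6}\bu$ and $\mu\simeq\lambda$, these are the bounds stated for $\bw$. \qed

\end{document}
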